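\documentclass{amsart}
\usepackage{amsmath,amssymb}

\def\R{\mathbb{R}}
\def\eps{\varepsilon}
\def\HH{\mathcal{H}}
\def\PP{\mathcal{P}}
\def\MM{\mathcal{M}}
\def\NN{\mathcal{N}}
\def\QQ{\mathcal{Q}}
\def\PosS{\{u>0\}}
\DeclareMathOperator{\Inv}{Inv}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\title[Singular set and generic regularity]{The singular set and generic regularity in the fully nonlinear Alt-Phillips equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the singular part of the free boundary for $F(D^2u)=u^{\gamma-1}$, $u\ge0$, where $\gamma\in(1,2)$ and $F$ is any convex uniformly elliptic operator. Blow-ups can spiral, and yet every stratum of the singular set is $C^{1,\alpha}$-rectifiable. We then prove Schaeffer's conjecture for this equation in low dimensions: almost every member of a monotone family has no singular points. This holds up to dimension three for every such $F$, and in dimension four if $F$ is homogeneous and smooth away from the origin. The three-dimensional result also covers the fully nonlinear obstacle problem.
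\end{abstract}

\maketitle

\section{Introduction}
Let $\Omega\subset\R^d$ be a domain, $d\ge2$, and let $\gamma\in(1,2)$. The \textit{fully nonlinear Alt-Phillips equation} is
\begin{equation}\label{Eq}
F(D^2u)=u^{\gamma-1},\qquad u\ge0\qquad\text{in }\Omega.
\end{equation}
Throughout the paper, $F$ is convex and uniformly elliptic with $F(0)=0$. It need not be differentiable, so Bellman operators and the maximal Pucci operator are included.

The classical case $F=\Delta$ describes a gas reacting in a porous catalyst \cite{A}, and its theory goes back to Alt-Phillips \cite{AP}. The endpoint $\gamma=1$, with right-hand side $\chi_{\PosS}$, is the obstacle problem.

At a point $x_0$ of the \textit{free boundary} $\Gamma(u)=\Omega\cap\partial\PosS$, the natural rescalings are
$$u_{x_0,r}(x)=r^{-\beta}u(x_0+rx),\qquad \beta=\frac{2}{2-\gamma}>2.$$
Their subsequential limits as $r\to0$ are the \textit{blow-ups}. The point is \textit{singular} if the contact set $\{u=0\}$ has density zero there, and \textit{regular} otherwise. We denote the singular set by $\Sigma(u)$. For a blow-up $U$, let
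$$\Inv(U)=\{e\in\R^d: D_eU\equiv0\}.$$
For $0\le k\le d-1$, the \textit{stratum} $\Sigma^k(u)$ consists of the singular points where the largest dimension of $\Inv(U)$, among all blow-ups, is $k$.

Wu-Yu \cite{WY} proved the optimal regularity of solutions to \eqref{Eq}, and showed that $\Gamma(u)$ is a $C^1$-hypersurface near regular points.\footnote{For the second result they take $F$ homogeneous or differentiable at $0$. This is used only to make the rescaled operators converge to a homogeneous one, which happens for every convex $F$; see Section 2.} For smooth $F$, Zahl \cite{Z} recently showed that flat free boundaries are smooth. These works leave two questions open: \textit{what is the structure of the singular set, and is it present for a typical solution?}

For the obstacle problem, the first question was answered by Caffarelli \cite{C2} when $F=\Delta$, and by Savin-Yu \cite{SY} for convex $F\in C^1$. There, singular blow-ups are quadratic polynomials. For $\gamma>1$ no such list is available, even for the Laplacian, except in the plane \cite{BBLT}.

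When $F=\Delta$ and $\gamma\in(1,2)$, Bonorino \cite{B} placed $\Sigma(u)$ locally in a Lipschitz hypersurface. Carducci-Tortone \cite{CT} proved uniqueness of blow-ups and $C^1$-regularity of the strata if $d\le4$ or $\gamma<\frac32+\frac1{2(d-1)}$. In the same range, Choi-Kim-Lee \cite{CKL} obtained second blow-ups and $C^{1,\alpha}$-coverings. These last two works rest on the Weiss monotonicity formula and on a spectral condition for the limiting cone.

The second question is Schaeffer's conjecture \cite{S}. For monotone families in the classical obstacle problem, it was proved by Monneau \cite{M} for $d=2$ and by Figalli, Ros-Oton and Serra \cite{FRS1} for $d\le4$. Recent preprints treat $d=5$ and $d=6$ \cite{K,D6}. For minimizers of the Alt-Caffarelli and Alt-Phillips energies, see Fern\'andez-Real and Yu \cite{FY}.

For a general $F$ in \eqref{Eq}, one has no monotonicity formula, no classification of blow-ups, and no linearization with continuous coefficients. Our first result shows that the singular set can be described all the same. A constant is \textit{universal} if it depends only on $d$, $\gamma$ and the ellipticity of $F$.

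\begin{thm}\label{Structure}
Let $u$ solve \eqref{Eq}. For a universal $\alpha>0$, the following hold.
\begin{enumerate}
\item $\Gamma(u)$ has locally finite $\HH^{d-1}$-measure.
\item Let $U$ be any blow-up at $x_0\in\Sigma(u)$, and let $\eps>0$. Near $x_0$, the whole set $\Sigma(u)$ lies in an $\eps$-Lipschitz graph over $\Inv(U)$.
\item $\Sigma^{d-1}(u)$ is relatively open in $\Sigma(u)$, and is locally contained in a $C^{1,\alpha}$-hypersurface. At each of its points the blow-up is unique, of the form $|a\cdot x|^\beta$.
\item For $1\le k\le d-2$, the stratum $\Sigma^k(u)$ is covered by countably many $C^{1,\alpha}$-manifolds of dimension $k$ and countably many Lipschitz graphs of dimension $k-1$.
\end{enumerate}
\end{thm}

For the Laplacian, this requires no restriction on $d$ or $\gamma$. The usual route to such a theorem goes through uniqueness of blow-ups, which fails here.

\begin{thm}\label{Spiral}
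Let $d=3$ and $\gamma\in(1,2)$. There are a convex uniformly elliptic $F$, homogeneous and smooth away from $0$, and an entire solution with $\{u=0\}=\{0\}$ that has a continuum of blow-ups at the origin. None of them is homogeneous.
\end{thm}

We turn to the second question. Solutions $(u_t)$ to \eqref{Eq}, indexed by an open interval, form a \textit{monotone family} if $u_t(x)$ is continuous in $(x,t)$, nondecreasing in $t$, and
\begin{equation}\label{Mono}
\liminf_{s\downarrow t}\ \min_K\frac{u_s-u_t}{s-t}>0\quad\text{for every $t$ and every compact }K\subset\{u_t>0\}.
\end{equation}
For $s\le0$, the statement $\HH^s(E)=0$ means that $E$ is empty. Our main result is the following.

\begin{thm}\label{Generic}
Let $(u_t)$ be a monotone family.
\begin{enumerate}
\item For almost every $t$, we have $\HH^{d-3}(\Sigma(u_t))=0$. This also holds for $\gamma=1$.
\item If $\gamma\in(1,2)$, and $F$ is homogeneous and smooth away from $0$, then $\HH^{d-4}(\Sigma(u_t))=0$ for almost every $t$.
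\end{enumerate}
\end{thm}

\begin{cor}\label{Dirichlet}
Let $\gamma\in(1,2)$ and let $\Omega$ be smooth and bounded. Suppose that $d\le3$, or that $d=4$ and $F$ is as in Theorem \ref{Generic}(2). Among positive $g\in C(\partial\Omega)$, the data whose solution has no singular point form an open and dense set. For each positive $g$, this set contains $g+t$ for almost every $t>0$.
\end{cor}

We do not know whether the restrictions on the dimension are necessary.

The proofs are based on one observation. Since $F$ is convex and $u^{\gamma-1}$ is concave in $u$, for any two solutions $u,\tilde u$ and any vector $z$ the function
\begin{equation}\label{Key}
v(x)=\tilde u(x+z)-u(x)-z\cdot\nabla u(x)
\end{equation}
is a supersolution of the equation linearized at $u$. If $\tilde u\ge u$, its negative part is $O(|z|^2)$. If also $0\in\Sigma(u)$ and $\tilde u(z)=0$, its positive part cannot dominate its negative part. This constrains the direction of $z$, which leads to Theorem \ref{Structure}. It also constrains the size of $\tilde u-u$, which leads to Theorem \ref{Generic}.

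Several tools are borrowed. The barrier in Section 2 is from \cite{WY}. The convexity estimate in Section 3 is a quantitative form of \cite[Lemma 4.1]{WY}, in the spirit of \cite{C1}. The combination of `cleaning' estimates with a dimension count is the strategy of \cite{FRS1}. Related uses of semiconvexity occur in Stefan problems \cite{FRS2,EKM,CCT}.

The paper is organized as follows. Section 2 contains preliminaries. In Section 3, we prove the convexity estimate and bound the measure of the free boundary. Section 4 concerns blow-ups at singular points, and Section 5 completes the proof of Theorem \ref{Structure}. The two parts of Theorem \ref{Generic} are proved in Sections 6 and 7. The spiraling solution is built in Section 8.

\section{Preliminaries and notations}
The first subsection records general facts. The second introduces the classes of solutions and the linearized operator. We write
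$$q=\gamma-1,\qquad w=u^{1/\beta},\qquad\text{so that}\quad u^q=w^{\beta-2},\quad u^{q-1}=w^{-2}.$$
The letter $\alpha$ denotes a universal exponent in $(0,1)$, which is decreased finitely many times.

\subsection{Elliptic operators and rectifiable sets}
Let $\MM^\pm$ be the Pucci operators with constants $1/\Lambda$ and $\Lambda$. Our assumption is that $F$ is convex, $F(0)=0$, and
\begin{equation}\label{Ell}
\MM^-(N)\le F(M+N)-F(M)\le\MM^+(N).
\end{equation}
We call $F$ homogeneous if $F(\lambda M)=\lambda F(M)$ for $\lambda>0$. The rescaling $u_{x_0,r}$ solves \eqref{Eq} for the operator $F_r(M)=r^{2-\beta}F(r^{\beta-2}M)$. By convexity, $F_r$ decreases as $r\downarrow0$, so it converges locally uniformly to a homogeneous operator. In particular,
\begin{equation}\label{AlmostHom}
F(2M)-2F(M)=o(|M|)\quad\text{as }M\to0.
\end{equation}

We freely use the Krylov-Safonov and Evans-Krylov estimates \cite{CC,GT}. One consequence is needed in quantitative form.

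\begin{lem}\label{Spread}
Let $D$ be open and connected, $K\subset D$ compact, and $N\ge0$. There are $c,\rho_0>0$, depending on these data and $\Lambda$, and a universal $p$ with the following property. Suppose $v\ge0$ satisfies $\MM^-(D^2v)\le Nv$ in $D$, and $\MM^-(D^2v)\le Nv-m$ in $B_\rho(y)$, where $m>0$, $y\in K$ and $\rho\le\rho_0$. Then $v\ge cm\rho^p$ on $K$.
\end{lem}
\begin{proof}
For small $c$, the function $v-cm(\rho^2-|x-y|^2)$ has no negative minimum in $B_\rho(y)$. Hence $v\ge cm\rho^2/2$ in $B_{\rho/2}(y)$. Now apply the weak Harnack inequality along a chain of balls.
\end{proof}

A \textit{tangent direction} of a set $E$ at $x$ is a limit of $(x_j-x)/|x_j-x|$ with $E\ni x_j\to x$. The next lemma is of a standard type; compare \cite{N,FRS1}.

\begin{lem}\label{Sard}
Let $E\subset\R^d$.
\begin{enumerate}
\item If at each point of $E$ the tangent directions lie in a $k$-dimensional subspace, then $E$ is covered by countably many $k$-dimensional Lipschitz graphs.
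\item Suppose that $E$ is so covered, and that $\tau:E\to\R$ satisfies $|\tau(x)-\tau(y)|\le C|x-y|^m$ for an integer $m\ge2$. Then $\HH^{k-m}(\tau^{-1}(t))=0$ for almost every $t$.
\end{enumerate}
\end{lem}
\begin{proof}
For (1), split $E$ into countably many pieces, in each of which all secants make an angle at most $\pi/4$ with one fixed subspace.

For (2), we may assume that $E$ is a compact subset of $\R^k$, and then that $k\ge m$. Let $x$ be a density point of $E$, and fix an integer $n$. If $y\in E$ is close to $x$, the two points are joined within $E$ by $n$ steps of length at most $3|x-y|/n$. Thus $|\tau(x)-\tau(y)|\le Cn^{1-m}|x-y|^m$, and the oscillation of $\tau$ on $B_r(x)$ is $o(r^m)$.

By Vitali's theorem, with the null remainder covered separately, $E$ is covered by balls of radii $r_i\le\eps$ such that $\sum r_i^{k-m}|I_i|\le\eps$. Here $I_i$ is an interval containing the values of $\tau$ on the $i$-th ball. So $\sum r_i^{k-m}\chi_{I_i}(t)\to0$ for almost every $t$ along $\eps=2^{-j}$.
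\end{proof}

\subsection{The fully nonlinear Alt-Phillips problem}
By \cite[Theorem 1.2]{WY}, a solution in $B_1$ satisfies, with universal constants,
\begin{equation}\label{WYEst}
\|u\|_{C^{2,\alpha}(B_{1/2})}\le C(u(0)+1).
\end{equation}
Let $\PP$ be the class of solutions in $B_4$ with $u(0)=0$, for any convex operator as in \eqref{Ell}. By \eqref{WYEst}, this class is compact in $C^2_{loc}(B_4)$. Applying \eqref{WYEst} to $u_{x,r}$ with $r=cw(x)$ gives a universal $C_1\ge1$ such that
\begin{equation}\label{Bounds}
|\nabla w|\le C_1\quad\text{and}\quad|D^2u|\le C_1w^{\beta-2}\quad\text{in }B_2,\quad\text{for }u\in\PP.
\end{equation}

At each $x\in\PosS$, choose a subgradient $A(x)$ of $F$ at $D^2u(x)$. Its eigenvalues lie in $[1/\Lambda,\Lambda]$. The \textit{linearized operator} is
$$Lv=A:D^2v-qw^{-2}v.$$
For continuous $f$, we write $Lv\le f$ in an open subset of $\PosS$ if, on compact subsets, $v$ is a uniform limit of $C^2$ functions that satisfy this inequality pointwise. Then $\MM^-(D^2v)\le qw^{-2}v+f$ in the viscosity sense. When $f=0$ we call $v$ a \textit{supersolution}. Supersolutions form a convex cone that contains the positive constants, and they obey the minimum principle.

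If $\tilde u$ is another solution for the same $F$, then $A:D^2(\tilde u-u)\le\tilde u^q-u^q$. The strict concavity of $s^q$ gives
\begin{equation}\label{Diff}
L(\tilde u-u)\le-c\,u^q\min\Big\{1,\frac{(\tilde u-u)^2}{u^2}\Big\}.
\end{equation}
Taking difference quotients, we see that $D_eu$ is a supersolution for every $e\in\R^d$.

Convexity and $F(0)=0$ give $Lu\ge(1-q)u^q$. Young's inequality gives $L|x-x_0|^\beta\le Cu^q$. Hence, for a universal $a_0$,
\begin{equation}\label{Barrier}
L(|x-x_0|^\beta-a_0u)\le0.
\end{equation}
The minimum principle then yields \textit{non-degeneracy}: $\sup_{B_r(x_0)}u\ge r^\beta/a_0$ if $x_0\in\overline{\PosS}$. It also yields a variant of \cite[Lemma 2.2]{WY}. Define $\eta$ by $2^{\beta+1}a_0\eta^\beta=1$.

\begin{lem}\label{Positivity}
Let $D\subset B_r\cap\PosS$ be open, and let $v\in C(\overline D)$ be a supersolution in $D$. Suppose that, for some $m>0$, we have $v\ge-m$ in $D$ and $v\ge m$ in $D\cap\{w\ge\eta r\}$. Then
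$$v\ge-\sup_{B_r\cap\partial D}\big(v^-+m(\eta r)^{-\beta}u\big)\quad\text{in }D\cap B_{r/2}.$$
\end{lem}
\begin{proof}
Take $r=m=1$ and call the supremum $\sigma$. For $x_0\in D\cap B_{1/2}$ with $w(x_0)<\eta$, the supersolution
$$v+\sigma+2^{\beta+1}(|x-x_0|^\beta-a_0u)$$
is nonnegative on the boundary of $D\cap\{w<\eta\}$. Indeed, it is at least $-1+2-1$ on $\partial B_1$, at least $1-1$ on $D\cap\{w=\eta\}$, and at least $0$ on $B_1\cap\partial D$. Evaluate it at $x_0$.
\end{proof}

\begin{lem}\label{Decay}
Let $W\ge0$ be Lipschitz in $B_1$. Let $v\le1$ be continuous, with $\{v>0\}\subset\{W>0\}$ and $\MM^+(D^2v)\ge\frac q2W^{-2}v$ in $\{v>0\}$. Then $v\le4W^\delta$ in $B_{3/4}$, where $\delta>0$ depends only on universal constants and the Lipschitz constant of $W$.
\end{lem}
\begin{proof}
Let $x_0\in B_{3/4}$ with $W(x_0)>0$, and put $\phi=(|x-x_0|^2+W(x_0)^2)^{\delta/2}$. Then $\MM^+(D^2\phi)\le C\delta W^{-2}\phi$. For small $\delta$, compare $v$ with $4\phi$ in $B_{1/4}(x_0)$.
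\end{proof}

\section{Convexity estimate and consequences}
In this section we show that solutions become convex near the contact set at a power rate.

Let $\eps_0$ be a small universal constant, chosen below. Let $\PP_*$ consist of those $u\in\PP$ whose operator satisfies $F(2M)-2F(M)\le\eps_0|M|$ for $|M|\le C_1$. By \eqref{AlmostHom}, rescalings of any solution at contact points lie in $\PP_*$ for small $r$, locally uniformly in the center. For $u\in\PP_*$,
\begin{equation}\label{Euler}
A:D^2u\le F(2D^2u)-F(D^2u)\le(1+C_1\eps_0)u^q\quad\text{in }B_2\cap\PosS.
\end{equation}

For $x\in B_{3/2}$ with $0<w(x)\le1$, let $B(x)$ be the ball with center $x$ and radius $w(x)/(2C_1)$. There, $w$ lies between $\frac12w(x)$ and $\frac32w(x)$. Moreover,
\begin{equation}\label{GradBall}
|\nabla w|\ge c\ \text{ on a ball of radius $cw(x)$ inside }\tfrac34B(x).
\end{equation}
To see this, rescale so that $w(x)=1$. Since $\MM^+(D^2u)\ge c$, the maximum of $u$ on $\frac12B(x)$ exceeds $u(x)+c$. So $|\nabla u|\ge c$ at some point there, and \eqref{Bounds} extends this to a ball.

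\begin{prop}\label{Convex}
For $u\in\PP_*$, $x\in B_1$ and $|z|\le1/2$, we have
$$u(x+z)-u(x)-z\cdot\nabla u(x)\ge-C|z|^2w(x)^{\beta-2+\alpha}$$
with universal constants. In particular, $D^2u\ge-Cw^{\beta-2+\alpha}I$ in $B_1$.
\end{prop}
\begin{proof}
Let $v$ be the left-hand side. It is a supersolution, and is nonnegative on $\{u=0\}$.

\textit{Step 1: $v\ge-C|z|^2u^q$ in $B_{3/2}$.}

Where $|z|\le w$, this follows from Taylor's formula and \eqref{Bounds}. Elsewhere, we use $v\ge-w^\beta-C|z|w^{\beta-1}$.

\textit{Step 2: If $v\ge-Ku^q$ in $B(x)\subset B_{3/2}$, then $v(x)\ge-(1-\theta)Ku^q(x)$ for a universal $\theta>0$.}

By \eqref{Euler},
\begin{align*}
L(u^q)&=qu^{q-1}(A:D^2u-u^q)-q(1-q)u^{q-2}A\nabla u\cdot\nabla u\\
&\le u^{2q-1}(C\eps_0-c|\nabla w|^2).
\end{align*}
Rescale so that $w(x)=1$. For a universal $C'$, the function $g=v/K+u^q+C'\eps_0$ is nonnegative and satisfies $Lg\le-c|\nabla w|^2$ in $B(x)$. By \eqref{GradBall} and Lemma \ref{Spread}, we have $g(x)\ge2\theta$, with $\theta$ independent of $\eps_0$. We fix $\eps_0=\theta/C'$.

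\textit{Step 3: Iteration.}

Let $\mu=v^-/u^q$ and $x_0\in B_1\cap\PosS$. Step 2 gives points $x_{n+1}\in\overline{B(x_n)}$ with $\mu(x_n)\le(1-\theta)\mu(x_{n+1})$. Since $w(x_n)\le(3/2)^nw(x_0)$, the balls stay in $B_{3/2}$ as long as $(3/2)^nw(x_0)\le1/4$. Applying Step 1 at the last point gives $\mu(x_0)\le C|z|^2w(x_0)^\alpha$.
\end{proof}

Consequently, every limit of $(u_j)_{0,r_j}$ with $u_j\in\PP_*$ and $r_j\to0$ is convex. The rate also controls the size of the free boundary.

\begin{proof}[Proof of Theorem \ref{Structure}(1)]
We may assume $u\in\PP_*$. In $B_1\cap\PosS$, Proposition \ref{Convex} reads
$$wD^2w\ge-(\beta-1)\nabla w\otimes\nabla w-Cw^\alpha I.$$
Put $N=(|\nabla w|^2+w^\alpha)^{1/2}$ and $X=\nabla w/N$. The matrix $I-X\otimes X$ is nonnegative, and its product with $\nabla w\otimes\nabla w$ is at most $w^\alpha$. Therefore
$$\operatorname{div}X=\frac{(I-X\otimes X):D^2w}{N}-\frac{\alpha w^{\alpha-1}|\nabla w|^2}{2N^3}\ge-Cw^{\alpha/2-1}.$$
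Let $\zeta=(1-|x|)_+$. Testing with $\zeta\min\{(w/r-2)_+,4\}$ gives
\begin{equation}\label{Test}
\frac1r\int_{\{2r<w<6r\}}\zeta\,X\cdot\nabla w\le C+C\int_{\{w>2r\}}\zeta w^{\alpha/2-1}.
\end{equation}

Let $T_r$ be the $r$-neighborhood of $B_1\cap\{0<w<2r\}$, with $r$ small. By non-degeneracy, each point of $T_r$ is within $Cr$ of $\{w=4r\}$. By \eqref{GradBall}, it is within $Cr$ of a ball of radius $cr$ on which $2r<w<6r$ and $X\cdot\nabla w\ge c$. Since $\zeta$ is Lipschitz, a covering argument bounds $r^{-1}\int_{T_r}\zeta$ by $C$ plus $C$ times the left side of \eqref{Test}.

Thus the numbers $m_k=2^k\int_{T_{2^{-k}}}\zeta$ satisfy
$$m_k\le C+C\sum_{0\le j<k}2^{-j\alpha/2}m_j,$$
and so they are bounded. The $r$-neighborhood of $\Gamma(u)\cap B_{1/2}$ lies in $T_r$, so it has volume at most $Cr$.
\end{proof}

\section{Blow-up profiles at a singular point}
We start with the property of singular points on which the rest of the paper is based. Given $u$, we call a function $v$ \textit{mostly positive} in $B_r$ if, for some $m>0$,
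$$v\ge-m\ \text{ in }B_r\qquad\text{and}\qquad v\ge2m\ \text{ in }B_r\cap\{w\ge\eta r\}.$$

\begin{prop}\label{Criterion}
Let $u$ be a solution near $\overline{B_r}$ with $0\in\Sigma(u)$. Let $v\in C(\overline{B_r})$ be a supersolution in $B_r\cap\PosS$ with $v\ge0$ on $\{u=0\}$. Suppose that $v\le D_\xi u+C|x|^\beta$ near $0$, for some $\xi\in\R^d$ and some $C$. Then $v$ is not mostly positive in $B_r$.
\end{prop}
This applies to every directional derivative of $u$. By \eqref{Diff} and \eqref{Bounds}, it also applies to the function \eqref{Key} whenever $\tilde u(z)=0$.

\begin{proof}
Suppose that $v$ is mostly positive. For all small $\zeta\in\R^d$, Lemma \ref{Positivity} applies to $v+D_\zeta u$ in $B_r\cap\PosS$, with $3m/2$ in place of $m$. Hence $D_{\xi+\zeta}u\ge-C|x|^\beta$ near $0$.

Any blow-up $U$ then satisfies $D_{\xi+\zeta}U\ge0$, so that $U(-\xi-\zeta)\le U(0)=0$. Thus $U$ vanishes on a ball. By non-degeneracy, the rescalings converging to $U$ eventually vanish on a smaller ball. This contradicts $0\in\Sigma(u)$.
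\end{proof}

\begin{lem}\label{Closed}
Let $u_j\in\PP$ with $0\in\Sigma(u_j)$.
\begin{enumerate}
\item If $u_j\to u$, then $0\in\Sigma(u)$.
\item Suppose that $u_j\in\PP_*$, $r_j\to0$ and $(u_j)_{0,r_j}\to U$. Then either $\{U>0\}$ is connected, or $U$ is a convex function of one variable $x\cdot\nu$ that vanishes only on $\nu^\perp$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Non-degeneracy gives $0\in\Gamma(u)$. Suppose that $0$ is regular. Then the contact set of some blow-up has positive measure. Being convex, it contains a ball $-B$. Blowing up once more, we get a blow-up $U$ of $u$ that vanishes on the cone over $-B$.

By convexity, $D_eU\ge0$ for all $e\in B$, and $\nabla U\ne0$ in $\{U>0\}$. If $e$ is the center of $B$, it follows that $D_eU>0$ in $\{U>0\}$. So $D_eu_j$ is mostly positive in $B_r$ for a suitable small $r$ and all large $j$. This contradicts Proposition \ref{Criterion}.

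(2) By (1), the convex set $\{U=0\}$ has density zero at $0$, so it lies in a hyperplane. Its complement is connected unless it is the whole hyperplane. In that case, the convex function $U$ is constant on all parallel hyperplanes.
\end{proof}

The next estimate says that $u$ is almost invariant in the direction of any nearby contact point, however close that point is.

\begin{prop}\label{Secant}
Let $u_j\in\PP_*$ with $0\in\Sigma(u_j)$. Let $\tilde u_j\ge u_j$ solve the same equation as $u_j$, with $\tilde u_j(z_j)=0$ and $0<|z_j|\le2r_j\to0$. Suppose that $\bar u_j=(u_j)_{0,r_j}\to U$. Let $y_j^i\to y^i\in\{U>0\}$ for $i=1,2$, where each component of $\{U>0\}$ contains $y^1$ or $y^2$. Then, with $e_j=z_j/|z_j|$,
$$s_j:=\min_{i=1,2}|D_{e_j}\bar u_j(y^i_j)|=O(r_j^\alpha).$$
\end{prop}
\begin{proof}
Put $\zeta=z_j/r_j$ and
$$v=(\tilde u_j)_{0,r_j}(\cdot+\zeta)-\bar u_j-D_\zeta\bar u_j.$$
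Let $K=\overline{B_1}\cap\{U\ge\eta^\beta/2\}$. Choose an open set $D\Subset\{U>0\}$ that contains $K$, $y^1$ and $y^2$, and meets each component of $\{U>0\}$ in a connected set. Constants below may depend on these sets, but not on $j$.

Since $\tilde u_j\ge u_j$, Proposition \ref{Convex} gives $v\ge-m$ in $D\cup B_1$, with $m=C|\zeta|^2r_j^\alpha$. Hence $g=v+2m$ satisfies $g\ge|v|$. For large $j$, \eqref{Diff} gives
$$Lg\le-c\min\{1,(v+D_\zeta\bar u_j)^2\}\quad\text{in }D.$$
Using $\min\{1,(a+b)^2\}\ge\frac12\min\{1,b^2\}-|a|$, we obtain
$$\MM^-(D^2g)\le Cg-c\min\{1,(D_\zeta\bar u_j)^2\}\quad\text{in }D.$$

The Hessians of $\bar u_j$ are locally bounded, so $|D_\zeta\bar u_j|\ge|\zeta|s_j/2$ in both balls $B_{cs_j}(y_j^i)$. Lemma \ref{Spread}, applied in each component, gives $g\ge c|\zeta|^2s_j^{2+p}$ on $K$. If this were at least $4m$, then $v$ would be mostly positive in $B_1$, contradicting Proposition \ref{Criterion}. Thus $s_j^{2+p}\le Cr_j^\alpha$, and we decrease $\alpha$.
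\end{proof}

\begin{cor}\label{Tangent}
Let $u_j\le\tilde u_j$ be solutions in $\Omega$ for a fixed $F$, with $u_j\to u$ locally uniformly. Let $x_j\in\Sigma(u_j)$ and $x_j'\in\{\tilde u_j=0\}$ be distinct points converging to $x_0\in\Omega$, with $(x_j'-x_j)/|x_j'-x_j|\to e$. Then $e\in\Inv(U)$ for every blow-up $U$ of $u$ at $x_0$.
\end{cor}
\begin{proof}
Let $r_j\to0$ along the scales defining $U$, so slowly that $(u_j)_{x_j,r_j}\to U$ and $|x_j'-x_j|\le r_j$. If $\{U>0\}$ is connected, apply Proposition \ref{Secant} with $y^1=y^2$ arbitrary. Otherwise, apply it with $y^{1}=\nu$ and $y^2=-\nu$ to get $e\cdot\nu=0$.
\end{proof}

Finally, we treat one-dimensional profiles. Define
$$E(u,r)=\min_{|\nu|=1}\ r^{1-\beta}\sup_{B_r}|\nabla u-(D_\nu u)\nu|.$$

\begin{prop}\label{Top}
There is a universal $\bar\eps>0$ such that the following holds. If $u\in\PP$, $0\in\Sigma(u)$ and $E(u,1)\le\bar\eps$, then for some unit vector $\nu$,
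\begin{equation}\label{TopEst}
|\nabla u-(D_\nu u)\nu|\le C|x|^{\beta-1+\alpha}\quad\text{in }B_1.
\end{equation}
The blow-up at $0$ is unique, and equals $|a\cdot x|^\beta$ with $a$ parallel to $\nu$.
\end{prop}
\begin{proof}
We claim that $E(u,\theta)\le\theta^\alpha E(u,1)$ for a universal $\theta$, if $\bar\eps$ is small. Suppose that this fails for $u_j$ with $0<\eps_j=E(u_j,1)\to0$. After rotations, the minimum is attained at $\nu=e_d$.

\textit{Step 1: Compactness.}

Along a subsequence, $u_j\to U(x_d)$ in $B_1$, where $U^q/\Lambda\le U''\le\Lambda U^q$. By Lemma \ref{Closed}(1), $U$ vanishes only at $x_d=0$. Integrating, $U$ is comparable to $|x_d|^\beta$, and $h=U'$ has the sign of $x_d$ and size comparable to $|x_d|^{\beta-1}$.

Fix $i<d$ and put $v_j=D_iu_j/\eps_j$. Lemma \ref{Decay} gives $|v_j|\le4w_j^\delta$ in $B_{3/4}$. With interior H\"older estimates, a subsequence converges uniformly in $B_{1/2}$ to some $v$ that vanishes on $\{x_d=0\}$.

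\textit{Step 2: The ratio $v/h$ on each side.}

This step follows the scheme of \cite{DS}. Every $\phi\in\operatorname{span}\{v,h\}$ is a uniform limit of directional derivatives of $u_j$. So it obeys the Harnack inequality off the plane. Let $B_r^\pm=B_r\cap\{\pm x_d>0\}$, with $r\le1/2$. Applying Lemma \ref{Positivity} in $B_r^+\cap\{u_j>0\}$ and passing to the limit, we find a universal $\eta'$ such that
\begin{equation}\label{HalfPos}
\phi\ge-m\text{ in }B_r^+,\quad\phi\ge2m\text{ in }B_r\cap\{x_d\ge\eta'r\}\quad\Longrightarrow\quad\phi\ge0\text{ in }B^+_{r/2}.
\end{equation}
In particular, $|v|\le Ch$ in $B_{1/4}^+$.

Suppose that $ah\le v\le bh$ in $B_r^+$ and, say, $v\ge\frac{a+b}2h$ at $re_d/4$. The Harnack inequality gives $v-ah\ge c(b-a)r^{\beta-1}$ in $B_{r/2}\cap\{x_d\ge\eta'r/2\}$. Then \eqref{HalfPos} gives $v-ah\ge c'(b-a)h$ in $B^+_{r/4}$. We iterate this on both sides, and obtain universally bounded numbers $a^\pm$ and a universal $\alpha_1>0$ with
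\begin{equation}\label{Ratio}
|v-a^\pm h|\le C|x|^{\beta-1+\alpha_1}\quad\text{in }B^\pm_{1/4}.
\end{equation}

\textit{Step 3: The two sides agree.}

If $a^+\ne a^-$, then one of the functions $\pm(v-\frac{a^++a^-}2h)$ equals
$$\tfrac12|a^+-a^-|\,|h|+O(|x|^{\beta-1+\alpha_1}).$$
For a small $r$ and large $j$, a directional derivative of $u_j$ is then mostly positive in $B_r$. This contradicts Proposition \ref{Criterion}. So $a^+=a^-=:a_i$, and
$$|D_iu_j-\eps_ja_iD_du_j|\le\eps_j\big(C\theta^{\beta-1+\alpha_1}+o(1)\big)\quad\text{in }B_\theta.$$
The vectors $e_i-\eps_ja_ie_d$ form an almost orthonormal basis of a hyperplane. Hence $E(u_j,\theta)\le C\theta^{\alpha_1}\eps_j$ for large $j$. For $\alpha<\alpha_1$ and small $\theta$, this proves the claim.

\textit{Step 4: Conclusion.}

Iterating the claim gives $E(u,\theta^n)\le\theta^{n\alpha}\bar\eps$. Since $\sup_{B_r}|\nabla u|\ge cr^{\beta-1}$, consecutive optimal directions differ, up to sign, by at most $C\theta^{n\alpha}$. Their limit $\nu$ satisfies \eqref{TopEst}. Every blow-up is then a function of $x\cdot\nu$ that vanishes only at $0$ and solves $U''=cU^q$, with $c$ determined by $F$ and $\nu$. There is only one such function.
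\end{proof}

\section{Structure of the singular set}
In this section we complete the proof of Theorem \ref{Structure}. By a \textit{secant} of a set, we mean a unit vector parallel to the difference of two of its points.

Part (2) follows from Corollary \ref{Tangent} with $u_j=\tilde u_j=u$. Indeed, all secants of $\Sigma(u)\cap B_r(x_0)$ are as close to $\Inv(U)$ as we wish when $r$ is small.

Next, let $x_0\in\Sigma^{d-1}(u)$. Then $E(u_{x_0,r},1)<\bar\eps$ for some small $r$, and the same holds for nearby centers. By Proposition \ref{Top}, all nearby singular points $x$ lie in $\Sigma^{d-1}(u)$, have a unique blow-up, and satisfy \eqref{TopEst} with a vector $\nu_x$ and uniform constants. It remains to construct the $C^{1,\alpha}$-manifolds.

\begin{lem}\label{Flat}
Let $K\subset\Sigma(u)$ be compact. Assume one of the following:
\begin{enumerate}
\item $k=d-1$ and $K\subset\Sigma^{d-1}(u)$;
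\item $k\le d-2$, and $\dim\Inv(U)\le k$ for every limit $U$ of $u_{x_j,r_j}$ with $x_j\in K$ and $r_j\to0$.
\end{enumerate}
Then there is $C$ such that, for $x\in K$ and $r>0$, all secants of $\Sigma(u)\cap B_r(x)$ lie within $Cr^\alpha$ of a $k$-dimensional subspace $V_{x,r}$. In the first case, we can take $V_{x,r}=\nu_x^\perp$.
\end{lem}
\begin{proof}
Otherwise, the best constant tends to infinity along some $x_j\in K$ and $r_j\to0$. We may assume that $\bar u_j=u_{x_j,r_j}\to U$. Let $e_j$ be any secants, joining points $x_j',x_j''$ of $\Sigma(u)\cap B_{r_j}(x_j)$. Along a subsequence, $u_{x_j',r_j}$ converges to a translate of $U$. So Proposition \ref{Secant}, centered at $x_j'$, estimates $D_{e_j}\bar u_j$.

In case (1), \eqref{TopEst} gives $\nabla\bar u_j(\pm\nu_{x_j})=c_j^\pm\nu_{x_j}+O(r_j^\alpha)$, with $c^\pm_j$ bounded away from zero. Hence $e_j\cdot\nu_{x_j}=O(r_j^\alpha)$.

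In case (2), the set $\{U>0\}$ is connected. It contains points $y^1,\dots,y^{d-k}$ at which the gradients of $U$ are linearly independent. We get $e_j\cdot\nabla\bar u_j(y^i)=O(r_j^\alpha)$ for each $i$. So $e_j$ is within $O(r_j^\alpha)$ of the orthogonal complement of the vectors $\nabla\bar u_j(y^i)$.

In both cases the subspace does not depend on $e_j$. Taking nearly worst secants gives a contradiction.
\end{proof}

We use Whitney's extension theorem in the following form. Suppose that a set carries $k$-dimensional subspaces $T(x)$ with
\begin{equation}\label{Whitney}
|T(x)-T(x')|\le C|x-x'|^\alpha,\qquad\dist(x'-x,T(x))\le C|x-x'|^{1+\alpha}.
\end{equation}
Then it is locally contained in a $k$-dimensional $C^{1,\alpha}$-manifold.

\begin{proof}[Proof of Theorem \ref{Structure}(3) and (4)]
For (3), take $T(x)=\nu_x^\perp$. The second inequality in \eqref{Whitney} is Lemma \ref{Flat}. For the first, let $r=|x-x'|$, and use \eqref{TopEst} with both centers at a point of $B_r(x)$ where $|\nabla u|\ge cr^{\beta-1}$.

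For (4), let $K_n$ be the set of $x\in\Sigma(u)$ with $|x|\le n$ and $\dist(x,\partial\Omega)\ge5/n$, such that
$$\max_{e\in V,\,|e|=1}\ \sup_{B_1}|D_eu_{x,r}|\ge1/n$$
for all $r\le1/n$ and all subspaces $V$ of dimension $k+1$. These sets are compact, satisfy hypothesis (2) of Lemma \ref{Flat}, and cover $\Sigma^k(u)$.

Call a limit of secants of $\Sigma(u)\cap B_r(x)$, as $r\to0$, a \textit{limit secant} at $x$. Let $T(x)$ be their span. By Lemma \ref{Flat}, $\dim T(x)\le k$ on $K_n$. By Lemma \ref{Sard}(1), the points with $\dim T(x)\le k-1$ lie in countably many Lipschitz graphs of dimension $k-1$.

The remaining points of $K_n$ lie in the sets $K_{n,l}$ where some limit secants satisfy $|e_1\wedge\dots\wedge e_k|\ge1/l$. Let $x,x'\in K_{n,l}$ and $r=2|x-x'|$. The limit secants at both points are within $Cr^\alpha$ of $V_{x,r}$. Hence so are $T(x)$ and $T(x')$, with $C$ depending on $n$ and $l$. The same holds for the secant joining $x$ to $x'$. This gives \eqref{Whitney} on $K_{n,l}$.
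\end{proof}

\section{Generic regularity of the free boundary}
Let $(u_t)$ be a monotone family. We first show that the contact set recedes from every singular point at least like the square root of the parameter.

\begin{lem}\label{Cleaning}
If $x_0\in\Sigma(u_t)$, there is $C$ such that
$$u_s(x_0+z)>0\quad\text{whenever }|z|\le1/C\text{ and }s-t>C|z|^2.$$
\end{lem}
\begin{proof}
Take $x_0=0$ and fix $B_{2r}\Subset\Omega$. By monotonicity, it suffices to treat small $s-t$. Suppose that $u_s(z)=0$, and consider
$$v=u_s(\cdot+z)-u_t-D_zu_t=(u_s-u_t)(\cdot+z)+O(|z|^2)\quad\text{in }B_r.$$
The first term on the right is nonnegative. By \eqref{Mono}, it is at least $c(s-t)$ in $B_r\cap\{u_t\ge(\eta r)^\beta\}$ when $z$ is small. If $s-t>C|z|^2$ with $C$ large, then $v$ is mostly positive, with $m=c(s-t)/3$. This contradicts Proposition \ref{Criterion}.
\end{proof}

Let $S=\bigcup_t\Sigma(u_t)$. Taking $z=0$ shows that each $x\in S$ is singular for exactly one parameter $\tau(x)$. We sort the points by their constant in Lemma \ref{Cleaning}, and subdivide into sets of small diameter. This splits $S$ into countably many \textit{pieces}, on each of which
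\begin{equation}\label{Quadratic}
|\tau(x)-\tau(x')|\le C|x-x'|^2.
\end{equation}

\begin{proof}[Proof of Theorem \ref{Generic}(1)]
\textit{Step 1: The case $\gamma\in(1,2)$.}

Let $x_j\to x_0$ within one piece, so that $\tau(x_j)\to\tau(x_0)$. We apply Corollary \ref{Tangent} to the pairs $\{x_0,x_j\}$, ordered by their parameters. It shows that the tangent directions of the piece at $x_0$ lie in $\Inv(U)$, for any blow-up $U$ of $u_{\tau(x_0)}$ at $x_0$. By Lemma \ref{Sard} and \eqref{Quadratic}, for every $k\le d-1$,
\begin{equation}\label{Strata}
\HH^{k-2}(\Sigma^k(u_t))=0\quad\text{for almost every }t.
\end{equation}

\textit{Step 2: The case $\gamma=1$.}

Now $\beta=2$, and solutions satisfy a universal $C^{1,1}$-estimate near contact points \cite{L}. Put $L=A:D^2$, with $A$ measurable. We define supersolutions using $C^{1,1}$ functions and inequalities almost everywhere; the minimum principle follows from the Alexandrov-Bakelman-Pucci estimate.

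In $\PosS$ we have $Lu\ge1$ and $L(\tilde u-u)\le0$. Hence \eqref{Barrier}, non-degeneracy, Lemma \ref{Positivity}, Proposition \ref{Criterion} and Lemma \ref{Cleaning} hold with the same proofs. It remains to prove Corollary \ref{Tangent} for $x_0\in\Sigma(u)$.

As the contact set has density zero, the blow-up solves $F(D^2U)=1$ in $\R^d$. By the Evans-Krylov estimate, $U$ is a nonzero nonnegative quadratic form. Choose $r_j\to0$ so slowly that $\bar u_j=(u_j)_{x_j,r_j}\to U$ and $\zeta_j=(x_j'-x_j)/r_j\to0$. Put
$$v_j=|\zeta_j|^{-2}\big[(\tilde u_j)_{x_j,r_j}(\cdot+\zeta_j)-\bar u_j-D_{\zeta_j}\bar u_j\big].$$
Then $v_j\ge-C$ in $B_2$. Since $\bar u_j\to U$ in $C^2_{loc}(\{U>0\})$, we also have $v_j\ge U(e)-o(1)$ locally uniformly in $\{U>0\}$.

Suppose that $U(e)>0$. The functions $v_j^-$ vanish on $\{\bar u_j=0\}$, so they satisfy $\MM^+(D^2v_j^-)\ge0$ in $B_2$. They are bounded and tend to zero almost everywhere. By the local maximum principle, they tend to zero uniformly in $B_1$. Then $v_j$ is mostly positive in $B_1$, a contradiction. So $U(e)=0$, that is, $e\in\Inv(U)$.
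\end{proof}

\begin{proof}[Proof of Corollary \ref{Dirichlet}, given Theorem \ref{Generic}]
By Perron's method and comparison, each $g$ has a unique solution, which depends monotonically and continuously on $g$ in the uniform norm. Openness follows from Lemma \ref{Closed}(1), since for positive data the contact sets stay away from $\partial\Omega$.

Let $u_t$ have data $g+t$. We check \eqref{Mono}. For $s>t$, the function $v=(u_s-u_t)/(s-t)$ is a nonnegative supersolution for $u_t$, and equals $1$ on $\partial\Omega$. With $\rho=\dist(\cdot,\partial\Omega)$, we compare it with $e^{-N\rho}-e^{-N\delta}$ in a thin collar $\{\rho<\delta\}$, for large $N$. This gives $v\ge c$ near $\partial\Omega$, uniformly in $s$. By the maximum principle, every component of $\{u_t>0\}$ reaches $\partial\Omega$. The weak Harnack inequality now gives \eqref{Mono}.
\end{proof}

\section{The top stratum for smooth homogeneous operators}
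In this section, $F$ is homogeneous and smooth away from $0$, and constants may depend on $F$. In view of \eqref{Strata}, Theorem \ref{Generic}(2) concerns only $\Sigma^{d-1}$. We prove it through a third order expansion of the two sides of the solution.

For a function $P$, we have
$$F(D^2P_+^\beta)=(1+\NN(P))P_+^{\beta-2},\qquad\NN(P)=\beta F\big(PD^2P+(\beta-1)\nabla P\otimes\nabla P\big)-1.$$
Let $\QQ$ be the set of polynomials of degree at most $3$ with $\NN(P)=O(|x|^3)$. It is invariant under $P\mapsto P(r\,\cdot)/r$. Its linear members $\ell=a\cdot x$ form a compact set. The linearization at $\ell$ is
$$\NN'(\ell)\phi=\beta\big(\ell A_0:D^2\phi+2(\beta-1)A_0a\cdot\nabla\phi\big),\qquad A_0=DF(a\otimes a).$$
In suitable linear coordinates, $\ell$ is a positive multiple of $x_d$, and $\NN'(\ell)$ is a multiple of
\begin{equation}\label{Model}
x_d\Delta+bD_d,\qquad b=2\beta-2.
\end{equation}
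This operator sends $x_d^jp(x')$ to $j(j-1+b)x_d^{j-1}p+x_d^{j+1}\Delta'p$. So it maps homogeneous polynomials of degree $n$ onto those of degree $n-1$. By the implicit function theorem, $\QQ$ is a smooth manifold near $\ell$. Its tangent space consists of the polynomials of degree at most $3$ in the kernel of $\NN'(\ell)$.

\begin{lem}\label{Linear}
Let $v$ solve $A_0:D^2v=q\ell^{-2}v$ in $B_1\cap\{\ell>0\}$, with $|v|\le1$, and vanish continuously on $\{\ell=0\}$. Then $\phi=v/\ell^{\beta-1}$ solves $\NN'(\ell)\phi=0$, and $|D^n\phi|\le C_n$ in $B_{1/2}\cap\{\ell>0\}$ for all $n$.
\end{lem}
\begin{proof}
The equation for $\phi$ is a direct computation. We apply Lemma \ref{Positivity}, for the solution $\ell_+^\beta$, to $C\ell^{\beta-1}\pm v$. This gives $|v|\le C\ell^{\beta-1}$ locally, and interior estimates give $|\nabla v|\le C\ell^{\beta-2}$. So the tangential derivatives of $v$ satisfy the same hypotheses in smaller balls, and all tangential derivatives of $\phi$ are bounded.

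In the coordinates of \eqref{Model}, we have $D_d(x_d^bD_d\phi)=-x_d^b\Delta'\phi$. Since $\phi$ is bounded and $b>1$,
$$D_d\phi=-x_d\int_0^1s^b\Delta'\phi(x',sx_d)\,ds.$$
The remaining derivatives are bounded by induction.
\end{proof}

Fix $\sigma,\lambda\in(0,1)$ with $\lambda\beta\ge2+\sigma$, which is possible because $\beta>2$. For a pair $P=(P^+,P^-)$, write $U_P=(P^+)_+^\beta+(P^-)_+^\beta$.

\begin{prop}\label{Expansion}
Let $u\in\PP$ with $0\in\Sigma(u)$ and $E(u,1)$ small, and let $|\ell|^\beta$ be its blow-up at $0$. There are $P^\pm\in\QQ$, with bounded coefficients and $P^\pm=\pm\ell+O(|x|^2)$, such that
$$|u-U_P|\le C|x|^{\beta+2+\sigma}\quad\text{in }B_1.$$
\end{prop}
\begin{proof}
\textit{Step 1: $\big|u-|\ell|^\beta\big|\le C|x|^{\beta+\lambda}$.}

In the proof of Proposition \ref{Top}, the coefficients $DF(D^2u_j)$ now converge to $A_0$ off the plane. By Lemma \ref{Linear}, \eqref{Ratio} holds with $\alpha_1=1$. Hence \eqref{TopEst} holds with exponent $\lambda$.

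By compactness, $u_{0,r}$ is close to $|\ell|^\beta$ for all small $r$, uniformly in $u$. Interior estimates for the tangential derivatives then give $|\nabla D_eu|\le C|x|^{\beta-2+\lambda}$ on the axis $\R\nu$, for unit $e\perp\nu$. So $f(s)=u(s\nu)$ solves
$$F(\nu\otimes\nu)f''=(1+O(|s|^\lambda))f^q.$$
Multiplying by $f'$ and integrating twice gives the estimate on the axis. By \eqref{TopEst}, it holds everywhere.

\textit{Step 2: Improvement of approximation.}

\textit{Claim:} There are $\theta,\bar\delta>0$ and $C$ with the following property. Let $u\in\PP$, let $\ell\in\QQ$ be linear, and let $P^\pm\in\QQ$ and $0<\eps\le\bar\delta$. Suppose that
$$|u-U_P|\le\eps\quad\text{and}\quad|P^\pm\mp\ell|^\beta+|\NN(P^\pm)|\le\bar\delta\eps\quad\text{in }B_1.$$
Then there are $Q^\pm\in\QQ$ with $|Q^\pm-P^\pm|\le C\eps$ in $B_1$, and $|u-U_Q|\le\theta^{\beta+2+\sigma}\eps$ in $B_\theta$.

We argue along a sequence with $\bar\delta\to0$, omitting the index, and assume that $\ell$ converges. Put $v=(u-U_P)/\eps$ and $W=\max\{u,U_P\}^{1/\beta}$. We first show that
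\begin{equation}\label{Sub}
\MM^+(D^2|v|)\ge\tfrac q2W^{-2}|v|\quad\text{where }|v|>\bar\delta^{1/2}.
\end{equation}
Where at most one of $P^\pm$ is positive, this follows from
$$|u^q-U_P^q|\ge qW^{-2}\eps|v|\quad\text{and}\quad|F(D^2U_P)-U_P^q|\le C\bar\delta\eps W^{-2}.$$
Where both are positive, $U_P\le C(P^++P^-)^\beta\le C\bar\delta\eps$. So $U_P\le C\bar\delta^{1/2}u$ at the points in \eqref{Sub}. Since $|D^2U_P|\le CU_P^q$, we get $F(D^2u)-F(D^2U_P)\ge u^q/2$, which again gives \eqref{Sub}.

Lemma \ref{Decay} now yields $|v|\le\bar\delta^{1/2}+4W^\delta$ in $B_{3/4}$. Off the plane $\{\ell=0\}$, the function $v$ solves a linear equation that converges to the one in Lemma \ref{Linear}. So a subsequence converges uniformly in $B_{1/2}$. On $\{\pm\ell\ge0\}$, the limit is $\beta|\ell|^{\beta-1}\phi^\pm$, with $\phi^\pm$ smooth and $\NN'(\pm\ell)\phi^\pm=0$.

The cubic Taylor polynomials $T^\pm$ of $\phi^\pm$ are tangent to $\QQ$ at $\pm\ell$. Hence there are $Q^\pm=P^\pm+\eps T^\pm+o(\eps)$ in $\QQ$. They satisfy
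$$|u-U_Q|\le\eps\big(C\theta^{\beta+3}+o(1)\big)\quad\text{in }B_\theta.$$
For small $\theta$, this proves the claim.

\textit{Step 3: Iteration.}

After a fixed rescaling, the constant in Step 1 is a number $\eps_1$ as small as we like. Let $r_k=\theta^k$ and $P_0^\pm=\pm\ell$. We construct $P_k^\pm\in\QQ$ such that, in $B_{r_k}$,
\begin{gather}
|u-U_{P_k}|\le\eps_1r_k^{\beta+2+\sigma},\qquad|P_k^\pm\mp\ell|\le C_*\eps_1r_k^{1+\lambda},\label{Ind1}\\
|P_{k+1}^\pm-P_k^\pm|\le C\eps_1r_k^{3+\sigma}.\label{Ind2}
\end{gather}

Suppose that $P_0,\dots,P_k$ are given. By \eqref{Ind2}, the coefficients of $P_k^\pm\mp\ell$ are $O(\eps_1)$. As $\NN'(\pm\ell)$ maps cubics to quadratics, $D^3\NN(P_k^\pm)=O(\eps_1^2)$. So $|\NN(P_k^\pm)|\le C\eps_1^2r_k^3$ in $B_{r_k}$. Because $\lambda\beta\ge2+\sigma$, the claim applies to $u_{0,r_k}$ with $\eps=\eps_1r_k^{2+\sigma}$. It gives $P_{k+1}$, satisfying \eqref{Ind2} and the first bound in \eqref{Ind1}.

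For the second bound, let $r=r_{k+1}$. If $\eps_1$ is small, then $U_{P_{k+1}}=(P_{k+1}^\pm)^\beta$ on $B_{r/4}(\pm r\nu/2)$. There, Step 1 and the first bound give $|P_{k+1}^\pm\mp\ell|\le C\eps_1r^{1+\lambda}$, with $C$ independent of $C_*$. This extends to $B_r$ by the equivalence of norms on polynomials, and fixes $C_*$.

By \eqref{Ind2}, the pairs $P_k$ converge. By \eqref{Ind1}, the limit has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Generic}(2)]
We work in one piece of $S$. Suppose that it contains $0\in\Sigma^{d-1}(u_{t_0})$. Let $P_0^\pm=\pm\ell+O(|x|^2)$ be the polynomials of Proposition \ref{Expansion} at this point, and let $\nu=\nabla\ell/|\nabla\ell|$. Put
$$\Theta=P_0^++P_0^-=O(|x|^2).$$

Let $x_j\to0$ in the piece, with $r_j=|x_j|>0$, $x_j/r_j\to e$ and $t_j=\tau(x_j)$. For large $j$, Proposition \ref{Expansion} applies to $u_{t_j}$ at $x_j$, with uniform constants. Write its polynomials as $P_j^\pm$, in the original variable, labeled so that $\nabla P^+_j(x_j)\to\nabla\ell$. Then
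\begin{equation}\label{AtXj}
P_j^\pm(x_j)=0,\qquad\nabla(P_j^++P_j^-)(x_j)=0.
\end{equation}
Along a subsequence, $\varsigma(t_j-t_0)\ge0$ for a fixed sign $\varsigma$. Set
$$R_j^\pm=\varsigma(P_j^\pm-P_0^\pm),\qquad N_j^\pm=r_j^3+\sup_{B_{2r_j}}|R_j^\pm|.$$

\textit{Step 1: Every limit $\phi$ of $R^\pm_j(r_j\,\cdot)/N^\pm_j$ is a nonnegative constant.}

Take the sign $+$. On $r_jK$, with $K\subset\{\ell>0\}$ compact, the functions $u_{t_j}^{1/\beta}$ and $u_{t_0}^{1/\beta}$ differ from $P_j^+$ and $P_0^+$ by $O(r_j^{3+\sigma})$. As the family is monotone, $\phi\ge0$ in $\{\ell>0\}$.

Both $P_j^+(r_j\,\cdot)/r_j$ and $P_0^+(r_j\,\cdot)/r_j$ converge to $\ell$, and satisfy $\NN=O(r_j^3)$ in $B_2$. Since $N_j^+/r_j\ge r_j^2$, subtracting gives $\NN'(\ell)\phi=0$.

The top-degree part $\phi_n$ of the polynomial $\phi$ is then a solution of \eqref{Model}, nonnegative in the half-space. Integrating $\operatorname{div}(x_d^b\nabla\phi_n)=0$ over a half-ball gives $n\int x_d^b\phi_n=0$ on the half-sphere. So $\phi$ is constant.

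\textit{Step 2: Consequences for $\Theta$.}

Step 1 gives $N_j^\pm\le2R_j^\pm(x_j)+2r_j^3$ for large $j$, and $|\nabla R_j^\pm(x_j)|=o(N_j^\pm/r_j)$. By \eqref{AtXj}, we have $R_j^+(x_j)+R_j^-(x_j)=-\varsigma\Theta(x_j)$. Therefore
\begin{equation}\label{Size}
N_j^++N_j^-\le2|\Theta(x_j)|+4r_j^3\le Cr_j^2.
\end{equation}
Using \eqref{AtXj} again, we get $\nabla\Theta(x_j)=o(r_j)$ and $\ell(x_j)=O(r_j^2)$. Hence
$$e\in\nu^\perp\cap\ker D^2\Theta(0).$$

Consider the points of the top stratum where this intersection has dimension at most $d-2$. By Lemma \ref{Sard} and \eqref{Quadratic}, they form an $\HH^{d-4}$-null set for almost every $t$.

\textit{Step 3: Cubic cleaning at the remaining points.}

Now $\nu^\perp\subset\ker D^2\Theta(0)$, so $\Theta=c\ell^2+O(|x|^3)$. Then \eqref{Size} gives $N_j^+\le Cr_j^3$, and hence
$$|u_{t_j}-u_{t_0}|(r_j\nu)\le Cr_j^{\beta+2}.$$
On the other hand, \eqref{Mono} and Lemma \ref{Positivity} give $u_s-u_{t_0}\ge c(s-t_0)D_\nu u_{t_0}$ in a fixed ball, for $s>t_0$ close to $t_0$. Since $D_\nu u_{t_0}(r_j\nu)\ge cr_j^{\beta-1}$, we conclude that $t_j-t_0\le Cr_j^3$.

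The sequence was arbitrary. So at each remaining point $x$, we have $\tau(x')-\tau(x)\le C_x|x'-x|^3$ for nearby $x'$ in the piece. As for \eqref{Quadratic}, these points split into countably many sets on which $|\tau(x)-\tau(x')|\le C|x-x'|^3$. Lemma \ref{Sard}, with $k=d-1$ and $m=3$, completes the proof.
\end{proof}

\section{A spiraling solution}
In this last section we prove Theorem \ref{Spiral}. The solution bifurcates from the radial one, as in the Hopf bifurcation theorem of Crandall-Rabinowitz \cite{CR}. We use spherical coordinates $(r,\vartheta,\varphi)$ about the axis $e_3$.

\textit{Step 1: The operators.}

Let $M^\circ$ be the trace-free part of $M$, and let $|\cdot|$ be the Frobenius norm. Define
$$F_{\tau,\eps}(M)=\tr M+\tau\sqrt{|M^\circ|^2+\kappa(\tr M)^2}+\eps G(M),\qquad G(M)=\frac{\det(e_3,Me_3,M^2e_3)}{|M|^2}.$$
These operators are homogeneous and smooth away from $0$. They are invariant under rotations about $e_3$. They are also invariant under the reflection $x_3\mapsto-x_3$, which acts on matrices like the rotation by $\pi$.

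The eigenvalues of $M^\circ/|M^\circ|$ are at most $\sqrt{2/3}$ in absolute value. For $\kappa>0$ the square root is a Euclidean norm, whose Hessian is positive transversally to rays. Thus $F_{\tau,\eps}$ is convex and uniformly elliptic if $0<\tau<\sqrt{3/2}$, and first $\kappa>0$ and then $\eps$ are small.

On the unit sphere, $M_*=D^2|x|^\beta=\beta I+m\,e_r\otimes e_r$, with $m=\beta(\beta-2)$. The determinant in $G$ does not change when multiples of $I$ are added to $M$. It vanishes at $m\,e_r\otimes e_r$, where its derivative in the direction $N$ is
$$m^2\cos\vartheta\,\det\big(e_3,e_r,N(\cos\vartheta\,e_r-e_3)\big).$$
Consequently,
\begin{equation}\label{DG}
G(M_*)=0,\qquad DG(M_*):N=c\cos\vartheta\sin^2\vartheta\ (Ne_\vartheta\cdot e_\varphi),\quad c>0.
\end{equation}
In particular, there is a radial solution $g_\tau|x|^\beta$ that does not depend on $\eps$.

Let $\mu(\tau)$ be the ratio of the radial to the tangential eigenvalue of $DF_{\tau,0}(M_*)$. For $\kappa=0$, it equals $(\sqrt6+2\tau)/(\sqrt6-\tau)$, which increases from $1$ to $4$. For odd $k\ge3$, the numbers $k(k+1)/2-2=4,13,26,\dots$ have consecutive ratios less than $4$. So one of them lies strictly between $\beta-1$ and $4(\beta-1)$. We fix this $k$, a small $\kappa>0$, and $\tau_0$ such that
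\begin{equation}\label{Resonance}
k(k+1)=2\mu(\tau_0)(\beta-1)+4,\qquad\mu'(\tau_0)\ne0.
\end{equation}

\textit{Step 2: The bifurcation.}

We look for a solution
$$u=r^\beta g(\vartheta,\varphi-\omega\log r),$$
with $g$ close to $g_\tau$, even in $x_3$, and invariant under the rotation by $2\pi/k$. By the invariances of $F_{\tau,\eps}$, it suffices to solve the equation on the unit sphere. Write it as $\mathcal E(g,\tau,\omega,\eps)=0$. This is a smooth map from $C^{2,1/2}$ to $C^{0,1/2}$ functions with these symmetries.

Put $\mathcal D=\beta-\omega\partial_\varphi$. Up to a positive factor, the derivative of $\mathcal E$ in $g$ at $(g_\tau,\tau,\omega,0)$ is
$$\Delta_{\mathbb S^2}+\mu\mathcal D(\mathcal D-1)+2\mathcal D-q\beta(\mu(\beta-1)+2),$$
which equals
\begin{equation}\label{LinSphere}
\Delta_{\mathbb S^2}+2\mu(\beta-1)+4-\omega(\mu(2\beta-1)+2)\partial_\varphi+\mu\omega^2\partial_\varphi^2.
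\end{equation}
At $\tau=\tau_0$ and $\omega=0$, the kernel consists of spherical harmonics of degree $k$, by \eqref{Resonance}. The zonal one is odd in $x_3$. So in our class the kernel is spanned by $Y_1$ and $Y_2$, where $Y_1+iY_2=(x_1+ix_2)^k$.

For $\psi$ orthogonal to $Y_1$ and $Y_2$, define
$$\Phi(\psi,\tau,\omega;s,\eps)=s^{-1}\mathcal E\big(g_\tau+s(Y_1+\psi),\tau,\omega,\eps\big).$$
This extends smoothly to $s=0$, and vanishes at $(0,\tau_0,0;0,0)$. At that point, \eqref{LinSphere} shows that $D_\psi\Phi$ is an isomorphism onto the complement of the kernel, $\partial_\tau\Phi$ is a nonzero multiple of $Y_1$, and $\partial_\omega\Phi$ is a nonzero multiple of $Y_2$. The implicit function theorem gives smooth functions $(\psi,\tau,\omega)(s,\eps)$ that solve $\Phi=0$.

\textit{Step 3: The solution rotates.}

On the unit sphere, the $(e_\vartheta,e_\varphi)$-entry of the Hessian of $r^{\beta-k}(x_1+ix_2)^k$ is
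$$ik(k-1)\cos\vartheta\sin^{k-2}\vartheta\,e^{ik\varphi}.$$
By \eqref{DG}, at the base point we have $\partial_\eps\Phi=-ck(k-1)\cos^2\vartheta\,Y_2$. We differentiate $\Phi=0$ in $\eps$ and integrate against $Y_2$. This gives $\partial_\eps\omega(0,0)\ne0$.

Choose a small $\eps\ne0$, and then a small $s\ne0$, so that $\omega\ne0$. The function $g$ is positive and depends on $\varphi$. Since $\beta>2$, the function $u$ is a $C^2$ solution in all of $\R^3$, and it vanishes only at $0$. Its rescaling $u_{0,r}$ is its rotation through the angle $\omega\log r$. So the blow-ups at $0$ are exactly the rotations of $u$ about $e_3$, and none of them is homogeneous. \qed

\end{document}
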